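# Curvature measures and the quermassintegral inequalities for $k$-convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bounded $k$-convex domain in $\mathbf R^n$ satisfies the Aleksandrov–Fenchel inequalities, with the optimal constants, between any two of its quermassintegrals $W_0,\dots,W_k$, and that only balls give equality. The domain need not be star-shaped or outward minimizing. This is the sharp form of the inequalities of Chang and Wang. The proof is variational. It rests on the weak continuity of curvature measures in a class of sets that need not have positive reach, and on a Newton inequality for singular Hessian measures of nonconvex functions.

## 1. Introduction

The quermassintegrals of a convex body are the total masses of its curvature measures [S]. They make sense for any bounded open set $\Omega\subset\mathbf R^n$ with $C^2$ boundary. Let $H_j$ be the $j$-th elementary symmetric function of the principal curvatures of $\partial\Omega$, and put
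$$W_0=\frac{|\Omega|}{|B_1|},\qquad W_j=\frac{\int_{\partial\Omega}H_{j-1}}{\int_{\partial B_1}H_{j-1}}\quad(j\ge1).\tag{1.1}$$
For convex $\Omega$ the Aleksandrov–Fenchel inequalities give
$$W_l^{1/(n-l)}\le W_j^{1/(n-j)},\qquad 0\le l<j<n.\tag{1.2}$$

We call $\Omega$ *$k$-convex* if $H_1,\dots,H_k\ge0$. Trudinger [T] proposed that (1.2) holds for $k$-convex domains whenever $j\le k+1$. The argument in [T] is incomplete (see [GL]), and the problem has been studied in two directions since.

The first direction adds a global hypothesis. Guan and Li [GL] treated star-shaped domains. Huisken treated outward minimizing domains when $k=1$ (see [GL, FS]). Spiral-star-shaped and axisymmetric domains are considered in [L, SW].

The second direction keeps the hypothesis local. For $j\le k$, Chang and Wang [CW1] proved (1.2) up to a dimensional constant. The optimal constant in the comparison with volume was found in [CW2, Q]; see also [AFM]. In $\mathbf R^3$ the mean convex case has recently been settled [LL2, X1, X2]; see also [LL1].

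Our main result (Theorem 6.1) removes the constant from all the inequalities of Chang and Wang. Namely, *if $1\le k\le n-2$, then every bounded $k$-convex open set with $C^2$ boundary satisfies*
$$W_0^{1/n}\le W_1^{1/(n-1)}\le\cdots\le W_k^{1/(n-k)},\tag{1.3}$$
*and each inequality is strict unless the set is a ball.* For example, balls uniquely minimize the total scalar curvature among $3$-convex domains of given total mean curvature. The case $j=k+1$ of Trudinger's problem is not settled here; see Section 7.

We prove (1.3) by minimizing a deficit, so we need curvature measures for a compact class of nonsmooth sets. Federer's theory [F] requires positive reach, which is lost when the topology changes. The problem of going beyond positive reach is raised in the paper of Dai, Trudinger and Wang [DTW], where the mean curvature of graphs is treated. We use the sets $\{u+\varphi\le0\}$, where $u$ is a fixed smooth $(k+1)$-convex function and $\varphi\ge0$ is an arbitrary convex function. Their curvature measures are weakly continuous (Theorem 4.1).

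The other main ingredient is a Newton inequality (Theorem 2.1). A minimizer may have edges and worse singularities, and its Euler–Lagrange inequality holds only after integration over each normal cone. Hölder's inequality goes the wrong way for integrating the pointwise Newton inequalities. We show that the required inequality nevertheless survives the integration, with the same constant, even when the curvature is indefinite on part of the cone.

The Newton inequality is proved in Section 2. Section 3 contains two estimates for smooth domains, from which the weak continuity is derived in Section 4. The variational problem is studied in Section 5, and (1.3) is deduced in Section 6. We close with some remarks in Section 7.

The use of the Gauss map on the convex hull of a minimizer goes back to Almgren [A] and Kleiner [K]. The closest earlier work is that of Wei and Zhang [WZ] on convex bodies in hyperbolic space. They localize one-sided variations over exposed points, use the concavity of a curvature quotient on normal cones to make it a test function, and conclude by Newton inequalities for curvature measures. Section 5 follows this scheme, including their treatment of lower dimensional minimizers by restriction. What is added here is the theory needed for nonconvex sets.

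## 2. The Newton inequality

In this section we study Hessian measures on the graph of a subdifferential. We begin by recalling some standard facts.

Let $\Gamma_j$ be the cone of symmetric matrices with $\sigma_1,\dots,\sigma_j>0$, where $\sigma_i$ is the $i$-th elementary symmetric function of the eigenvalues. We set $\sigma_0=1$ and $\sigma_i=0$ for $i<0$. The cone $\Gamma_j$ is convex, and its closure is $\{\sigma_1,\dots,\sigma_j\ge0\}$. The functions $\sigma_j^{1/j}$ and $\sigma_{j+1}/\sigma_j$ are concave and nondecreasing on $\Gamma_j$. The restriction of $A\in\Gamma_j$ to a hyperplane lies in $\Gamma_{j-1}$, so $A$ has at least $j$ positive eigenvalues. See [CNS, HS, TW].

A function $w:\mathbf R^n\to(-\infty,\infty]$, $w\not\equiv\infty$, is *semiconvex* with constant $a$ if $w+\frac a2|x|^2$ is convex and lower semicontinuous. Write
$$G(w)=\{(x,p):p\in\partial w(x)\}.$$
Convergence $w_i\to w$ always means epi-convergence with a common constant $a$. That is, $\liminf w_i(x_i)\ge w(x)$ whenever $x_i\to x$, and for every $x$ there is such a sequence with $w_i(x_i)\to w(x)$.

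This convergence is metrizable. A sequence of nonnegative convex functions whose epigraphs meet a fixed compact set has a convergent subsequence, and the Legendre transform is continuous [RW, Chapter 7 and Theorem 11.34]. The subgradient inequality shows that, if $w_i\to w$, then
$$G(w_i)\ni(x_i,p_i)\to(x,p)\quad\Longrightarrow\quad(x,p)\in G(w),\ \ w_i(x_i)\to w(x).\tag{2.1}$$

For $y>a$ let $f=w+\frac y2|x|^2$. The map $\pi_y(x,p)=p+yx$ is bi-Lipschitz from $G(w)$ onto $\mathbf R^n$, and its inverse is given by $x=Df^*(z)$. At a point where $Df^*$ is differentiable, let $V$ be the range of $D^2f^*$, and put
$$A=(D^2f^*|_V)^{-1}-y,\qquad d=n-\dim V.$$
The tangent plane of $G(w)$ is then $\{(\xi,A\xi+\zeta):\xi\in V,\ \zeta\perp V\}$. Thus $V$ and $A$ are determined, $\mathcal H^n$-a.e., by the set $G(w)$. The second order difference quotients of $f$ and $f^*$ are Legendre transforms of each other. Hence at such a point
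$$\liminf_{t\downarrow0,\ \xi'\to\xi}\frac{w(x+t\xi')-w(x)-tp\cdot\xi'}{t^2/2}=\begin{cases}A\xi\cdot\xi,&\xi\in V,\\ \infty,&\xi\notin V.\end{cases}\tag{2.2}$$

The Hessian measures of $w$ (cf. [CH]) are
$$\Theta_j=\sigma_{j-d}(A)\,\rho,\qquad\text{where}\quad\rho=\det(I+A^2)^{-1/2}\,\mathcal H^n\llcorner G(w).$$
By the area formula, for bounded Borel sets $T\subset G(w)$,
$$|\pi_y(T)|=\int_T\det(A+y)\,d\rho=\sum_{j=0}^ny^{n-j}\Theta_j(T),\qquad|\pi_0(T)|\le|\Theta_n|(T).\tag{2.3}$$
If $w_i\to w$, then $Df_i^*\to Df^*$ locally uniformly for every $y>a$. Comparing coefficients in (2.3), we obtain
$$\Theta_j[w_i]\to\Theta_j[w]\quad\text{weakly in }\mathbf R^{2n}.\tag{2.4}$$

Fix a finite measure $m$ on $\mathbf R^n$ with the same null sets as the projection of $\rho$ to the $x$ variable. Disintegrate $\rho=\int\rho_x\,dm(x)$. Then $\rho_x$ is a nonzero measure on $\partial w(x)$, for which $\det(I+A^2)^{1/2}$ is locally integrable. Put
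$$\theta_j(x)=\binom nj^{-1}\int_{B_1}\sigma_{j-d}(A)\,d\rho_x,\qquad\theta^+(x)=\int_{B_1\cap\{A\ge0\}}\det A\,d\rho_x.$$

**Theorem 2.1.** *Let $1\le k\le n-2$, let $w$ be semiconvex, and let $O\subset\mathbf R^n$ be open. Suppose $\Theta_j\ge0$ on $O\times B_1$ for all $j\le k+1$. Then, for $m$-a.e. $x\in O$ with $\theta_k(x)>0$,*
$$\theta^+\le\theta_k\left(\frac{\theta_{k+1}}{\theta_k}\right)^{n-k}.\tag{2.5}$$

For smooth $w$ this follows from the classical Newton inequalities. The general case requires two lemmas. The first is a real analogue of an inequality of Kołodziej and Dinew [D], and is proved by their approximation method. We write $\mathrm{MA}[f](E)=|\partial f(E)|$.

**Lemma 2.1.** *Let $f_0,f_1$ be finite convex functions on $\mathbf R^n$. If $\mathrm{MA}[f_i]\ge a_i^nm$ for Borel functions $a_i\ge0$, then $\mathrm{MA}[f_0+f_1]\ge(a_0+a_1)^nm$.*

**Proof.** Divide a ball $B$ into finitely many small Borel sets $E_l$ and choose $x_l\in E_l$. Let $\tilde f_i$ be the convex solution of
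$$\mathrm{MA}[\tilde f_i]=\sum_l\mathrm{MA}[f_i](E_l)\,\delta_{x_l}\ \text{ in }B,\qquad\tilde f_i=f_i\ \text{ on }\partial B.$$
By Aleksandrov's existence, uniqueness and stability theorems [Gu, Chapter 1], $\tilde f_i\to f_i$ locally uniformly as the diameters of the $E_l$ tend to zero. The Brunn–Minkowski inequality and the triangle inequality in $L^n(m)$ give
$$\mathrm{MA}[\tilde f_0+\tilde f_1](\{x_l\})\ge\int_{E_l}(a_0+a_1)^n\,dm.$$
The lemma follows from the weak continuity of $\mathrm{MA}$. $\square$

**Lemma 2.2.** *For $m$-a.e. $x$, the set $S=\partial w(x)$ has the following properties.*

(i) *The measure $\rho_x$ has support $S$ and is concentrated on the relative interior $\operatorname{ri}S$.*

(ii) *After modification on a $\rho_x$-null set, $V$ is constant on $\operatorname{ri}S$, and $p\mapsto A(p)$ is continuous and concave there.*

(iii) *If $d=0$, then $S$ is a point. If $d\ge1$, then for nonempty compact convex sets $P_0,P_1\subset S$, $0<t<1$ and $P_t=(1-t)P_0+tP_1$,*
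$$\rho_x(P_t)^{1/d}\ge(1-t)\rho_x(P_0)^{1/d}+t\rho_x(P_1)^{1/d}.\tag{2.6}$$

**Proof.** Adding $\frac a2|x|^2$ to $w$ translates each fibre, replaces $A$ by $A+a$, and preserves $\rho$ by (2.3). So we may assume that $w$ is convex. Put
$$\theta_x(P,y)=\int_P\det(A+y)\,d\rho_x.$$
We claim that for $m$-a.e. $x$, all $P_0,P_1,t$ as in (iii), and all $y_0,y_1>0$,
$$\theta_x(P_t,y_t)^{1/n}\ge(1-t)\theta_x(P_0,y_0)^{1/n}+t\theta_x(P_1,y_1)^{1/n},\tag{2.7}$$
where $y_t=(1-t)y_0+ty_1$.

First fix $t,y_0,y_1$ and two polytopes $P_0,P_1\subset\mathbf R^n$. Let $E$ be the closed set of points $x$ at which $\partial w(x)$ meets both polytopes, and suppose $E\ne\emptyset$. The functions
$$f_i(x)=\max_{p\in P_i}\big(p\cdot x-w^*(p)\big)+\frac{y_i}2|x|^2$$
are finite and convex. For $x\in E$ we have $\partial f_i(x)=(\partial w(x)\cap P_i)+y_ix$, and therefore
$$\partial\big((1-t)f_0+tf_1\big)(x)\subset(\partial w(x)\cap P_t)+y_tx.$$
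By (2.3), on $E$,
$$\mathrm{MA}[f_i]=\theta_x(P_i,y_i)\,m,\qquad\mathrm{MA}[(1-t)f_0+tf_1]\le\theta_x(P_t,y_t)\,m.$$
Lemma 2.1 gives (2.7) for $m$-a.e. $x\in E$. One null set serves for all rational $t,y_i$ and all polytopes with rational vertices. Approximating compact convex subsets of $S$ from outside proves the claim.

To prove (i), take $p\in S$, $P_1=\{p\}$, $y_0=y_1=1$, and $P_0=S\cap\overline B_R$ with $R$ large. Then
$$\theta_x(P_t,1)\ge(1-t)^n\theta_x(P_0,1)>0.$$
Letting $t\to1$ shows that $p\in\operatorname{spt}\rho_x$. If $p\in\operatorname{ri}S$, then $P_t\subset P_0\cap\operatorname{ri}S$. Letting $t\to0$ shows that the relative boundary is null.

For fixed $\xi$, the left side of (2.2) is a concave function of $p\in S$ with values in $[0,\infty]$. On $\operatorname{ri}S$ it is therefore either identically infinite, or finite and continuous. By (i), formula (2.2) holds on a dense subset of $\operatorname{ri}S$. This proves (ii).

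If $\xi\ne0$ is parallel to $S$, the left side of (2.2) is infinite on $\operatorname{ri}S$. Hence $d=0$ forces $S$ to be a point. If $d\ge1$, replace $y_i$ by $Ry_i$ in (2.7) and let $R\to\infty$. We obtain (2.7) with $y^{n-d}\rho_x(P)$ in place of $\theta_x(P,y)$. Letting $y_i\to\rho_x(P_i)^{1/d}$ gives (2.6). $\square$

**Proof of Theorem 2.1.** Let $x$ be as in Lemma 2.2, and put $P=\operatorname{ri}S\cap B_1$. Since $\theta_k>0$, we have $d\le k$. Set $i=k+1-d$ and $q=n-d$. The hypothesis and continuity give $A\in\overline\Gamma_i$ on $P$. Define
$$s_j(p,y)=\begin{cases}\sigma_j(A(p)-y),&A(p)-y\in\Gamma_j,\\0,&\text{otherwise},\end{cases}\qquad\Phi(y)=\int_Ps_i(p,y)\,d\rho_x(p).$$

**Step 1.** We claim that $\Phi^{1/(k+1)}$ is concave where it is positive. This is clear if $d=0$, so let $d\ge1$. By Lemma 2.2(ii), the set
$$\{(p,y,s):p\in P,\ 0<s<s_i(p,y)^{1/i}\}$$
is convex. Its slices $P_{y,s}$ are relatively open in $S$. Exhausting them by compact convex sets, we see from (2.6) that $\rho_x(P_{y,s})^{1/d}$ is concave on the convex set of $(y,s)$ for which $P_{y,s}\ne\emptyset$. Now
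$$\Phi(y)=\int_0^\infty is^{i-1}\rho_x(P_{y,s})\,ds.$$
Since $i-1+d=k$, the $k$-th root of the integrand is concave on that set. Thus $\Phi$ is a constant multiple of the section volume function of a convex set in $\mathbf R^{k+2}$. The claim follows from the Brunn–Minkowski inequality.

For $y\le0$, $\Phi$ is a polynomial, with
$$\Phi(0)=\binom n{k+1}\theta_{k+1},\qquad\Phi'(0-)=-(n-k)\binom nk\theta_k.$$
Put $R=\theta_{k+1}/\theta_k$. If $R=0$, then $\Phi(y)=0$ for $y\ge0$. Otherwise the concavity gives
$$\Phi(y)\le\Phi(0)(1-y/R)_+^{k+1}\qquad(y\ge0).\tag{2.8}$$

**Step 2.** Each $s_j$ is locally Lipschitz in $y$, vanishes for large $y$, and satisfies
$$-\partial_ys_j\le(q-j+1)s_{j-1}.$$
Integrating $l=q-i=n-k-1$ times, we get
$$s_q(p,0)\le l\int_0^\infty y^{l-1}s_i(p,y)\,dy.$$
The left side equals $\det A(p)$ if $A(p)\ge0$, and vanishes otherwise. Hence $\theta^+=0$ if $R=0$. If $R>0$, then (2.8) yields
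$$\theta^+\le l\,\Phi(0)\int_0^Ry^{l-1}(1-y/R)^{k+1}\,dy=\theta_{k+1}R^l=\theta_kR^{n-k}.\qquad\square$$

## 3. Monotonicity and a local estimate

All functions in this section are smooth, and $1\le k\le n-2$. For a smooth domain and $j\ge1$, let
$$d\omega_j=\frac{H_{j-1}}{j\binom nj|B_1|}\,d\mathcal H^{n-1}$$
on its boundary. Let $\omega_0$ be Lebesgue measure on the domain, divided by $|B_1|$. Then $\omega_j$ has total mass $W_j$. If the boundary moves with outward normal speed $f$, the first variation formula (see [GL]) reads
$$\frac d{dt}W_j=(n-j)\int f\,d\omega_{j+1}.\tag{3.1}$$
Note that a regular level set of a function with Hessian in $\overline\Gamma_{k+1}$ is $k$-convex.

**Lemma 3.1.** *Let $v_0\le v_1$ be smooth near the closure of a bounded open set $U$, with $D^2v_i\in\overline\Gamma_{k+1}$ and $v_0>0$ on $\partial U$. Suppose $0$ is a regular value of both functions. Then their sublevel sets in $U$ satisfy*
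$$W_j(\{v_1\le0\})\le W_j(\{v_0\le0\}),\qquad0\le j\le k.$$

**Proof.** The case $j=0$ is obvious. Put $v_t=(1-t)v_0+tv_1$. By Sard's theorem, after adding the same arbitrarily small affine function to $v_0$ and $v_1$, we may assume that $0$ is a regular value of $(x,t)\mapsto(v_t,Dv_t)$. At a zero of this map its Jacobian is $\pm\partial_tv_t\det D^2v_t$. So there are finitely many zeros, and each is a nondegenerate critical point.

Between the corresponding times, $W_j(\{v_t\le0\})$ is nonincreasing by (3.1). Near a nondegenerate critical point $x(t)$, the principal curvatures of $\{v_t=0\}$ are bounded by $C/|x-x(t)|$. By the Morse lemma, its area in $B_r(x(t))$ is at most $Cr^{n-1}$. Hence this ball contributes at most $Cr^{n-j}$ to $W_j$, uniformly in $t$. It follows that $W_j$ is continuous across the singular times. $\square$

**Lemma 3.2.** *Suppose $D^2v\in\overline\Gamma_{k+1}$ in $B_{3r}$ and $0$ is a regular value of $v$. Then the measures of $\{v\le0\}$ satisfy*
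$$\omega_j(B_r)\le(2r)^{n-j},\qquad0\le j\le k.\tag{3.2}$$

**Proof.** Take $T>\sup_{B_{2r}}|v|$. Let $\chi\ge0$ be smooth, convex and radial, with $\chi=0$ on $B_r$ and $\chi>T$ on $\partial B_{2r}$. Applying Sard's theorem to $-v/\chi$, we may multiply $\chi$ by a constant greater than $1$ so that $0$ is a regular value of $v+\chi$.

Apply Lemma 3.1 in $B_{2r}$ with $v_0=\chi-T$ and $v_1=v+\chi$. The set $\{v_0\le0\}$ is a ball of radius less than $2r$. The measures of $\{v_1\le0\}$ are nonnegative and agree with $\omega_j$ in $B_r$. This gives (3.2). $\square$

## 4. Weak convergence

Fix $1\le k\le n-2$ and a function $u\in C^\infty(\mathbf R^n)$, equal to a positive constant outside a compact set, such that
$$D^2u\in\Gamma_{k+1}\quad\text{on }\{u\le0\}.\tag{4.1}$$
Let $\mathcal F$ be the class of lower semicontinuous convex functions $\varphi:\mathbf R^n\to[0,\infty]$, $\varphi\not\equiv\infty$. For $\varphi\in\mathcal F$ write $v=u+\varphi$ and
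$$X_\varphi=\{v\le0\},\qquad Z_\varphi=\{x:v(x)=0,\ 0\in\partial v(x)\}.$$
Both sets are compact, the second by (2.1).

We call $\varphi$ *regular* if it is smooth near $X_\varphi$ and $Z_\varphi=\emptyset$. Every $\varphi\in\mathcal F$ is a limit of regular functions in $\mathcal F\cap C^\infty(\mathbf R^n)$. To see this, take Moreau envelopes, mollify, and add small positive constants chosen by Sard's theorem. For two functions this can be done so as to preserve their order.

For $x\in X=X_\varphi$, let $N(x)$ be the cone of vectors $p$ such that, for some $C$,
$$p\cdot(x'-x)\le C|x'-x|^2\quad\text{for all }x'\in X.$$
Put $\operatorname{Nor}X=\{(x,p):x\in X,\ p\in N(x)\}$.

**Lemma 4.1.** *Let $x_0\in X_\varphi\setminus Z_\varphi$. There are $r,\Lambda>0$ such that, for all $\varphi'\in\mathcal F$ sufficiently near $\varphi$, the set $Z_{\varphi'}$ misses $B_r(x_0)$ and*
$$\operatorname{Nor}X_{\varphi'}=G\big(\Lambda(u+\varphi')^+\big)\quad\text{in }B_r(x_0)\times B_2.$$

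**Proof.** Put $v'=u+\varphi'$, $X'=X_{\varphi'}$ and $w=\Lambda(v')^+$. By (2.1), we can choose $r$, $\Lambda$ and a neighbourhood of $\varphi$ so that
$$\Lambda|q|>2\quad\text{whenever }x\in B_{3r}(x_0),\ v'(x)\ge0,\ q\in\partial v'(x).\tag{4.2}$$
In particular $Z_{\varphi'}$ misses $B_r(x_0)$. If $(x,p)\in G(w)\cap(B_r(x_0)\times B_2)$, then (4.2) forces $x\in X'$. The subgradient inequality then shows that $(x,p)\in\operatorname{Nor}X'$.

Conversely, let $x\in X'\cap B_r(x_0)$. We claim that
$$w(z)\ge2\operatorname{dist}(z,X')\quad\text{for }z\in B_r(x).$$
Otherwise a minimum point of $w+2|\cdot-z|$ lies in $B_{3r}(x_0)\setminus X'$. At that point $\Lambda v'$ has a subgradient of norm at most $2$, contrary to (4.2).

Now let $(x,p)\in\operatorname{Nor}X'$ with $|p|<2$. Using a point of $X'$ nearest to $z$, we get
$$p\cdot(z-x)\le2\operatorname{dist}(z,X')+4C|z-x|^2\le w(z)+4C|z-x|^2.$$
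Hence $p\in\partial w(x)$. $\square$

By Lemma 4.1, the measures $\Theta_j$ are well defined on the part of $\operatorname{Nor}X_\varphi$ lying in $(\mathbf R^n\setminus Z_\varphi)\times B_2$. Since the fibres are cones, (2.3) gives
$$\Theta_j(\{(x,tp):(x,p)\in T\})=t^j\Theta_j(T),\qquad0<t\le1.\tag{4.3}$$
We define the *curvature measures* by
$$\omega_j[\varphi]=\frac{\Theta_j\llcorner\big((\mathbf R^n\setminus Z_\varphi)\times B_1\big)}{\binom nj|B_1|},$$
and abbreviate $\omega_j(E\times B_1)$ to $\omega_j(E)$. If $\varphi$ is regular and $\nu$ is the outer unit normal, then on $\{(x,t\nu):t>0\}$ we have $d\Theta_j=t^{j-1}H_{j-1}\,dt\,d\mathcal H^{n-1}$. So the notation agrees with that of Section 3. For a function $g$ on the unit sphere we write $\hat g(p)=g(p/|p|)$.

**Lemma 4.2.** *For $0<r<1$, the set $Z_\varphi$ can be covered by $Cr^{-(n-k-1)}$ balls of radius $r$.*

**Proof.** If $x\in Z_\varphi$, then $-Du(x)\in\partial\varphi(x)$. Hence
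$$(Du(x)-Du(z))\cdot(x-z)\le0\qquad(x,z\in Z_\varphi).$$
At a given point of $Z_\varphi$, the matrix $D^2u$ is positive definite on a subspace of dimension $k+1$. Write $x=(x^+,x^-)$, with $x^+$ in this subspace. Near the given point, the last inequality implies $|x^+-z^+|\le C|x^--z^-|$. Thus $Z_\varphi$ is locally a Lipschitz graph over a subset of $\mathbf R^{n-k-1}$, and the lemma follows by compactness. $\square$

**Theorem 4.1.** *Let $\varphi_i\to\varphi$ in $\mathcal F$.*

(i) *For $j\le k+1$, the measure $\omega_j[\varphi]$ is nonnegative, and*
$$\int\psi(x)\hat g(p)\,d\omega_j[\varphi_i]\to\int\psi(x)\hat g(p)\,d\omega_j[\varphi]\tag{4.4}$$
*for all $\psi\in C_c(\mathbf R^n\setminus Z_\varphi)$ and continuous $g$. When $j=0$ we take $\hat g\equiv1$.*

(ii) *For $j\le k$, all $\varphi'\in\mathcal F$ and all small $r$,*
$$\omega_j[\varphi'](\{\operatorname{dist}(\cdot,Z_\varphi)<r\})\le Cr^{k+1-j},\tag{4.5}$$
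*with $C$ independent of $\varphi'$. Moreover (4.4) holds for every continuous $\psi$.*

(iii) *For $j\le k$, the total mass $W_j(X_\varphi)$ of $\omega_j[\varphi]$ depends only on the set $X_\varphi$. It is continuous and nonincreasing in $\varphi$.*

**Proof.** Near a point outside $X_\varphi$, the sets $X_{\varphi_i}$ are eventually empty. Near a point of $X_\varphi\setminus Z_\varphi$, Lemma 4.1 and (2.4) give weak convergence of $\Theta_j$ in $\{|p|<2\}$. Approximation by regular functions shows that $\Theta_j\ge0$ there for $j\le k+1$. By (4.3), $\Theta_j$ vanishes on $\{|p|=1\}$, and also on $\{p=0\}$ if $j\ge1$. This proves (i).

Condition (4.1) holds in a fixed neighbourhood of $\{u\le0\}$. Hence (3.2) holds for all smooth regular members of $\mathcal F$ and all balls of radius less than a fixed $r_0$. By (i) it holds for every member of $\mathcal F$. Lemma 4.2 now gives (4.5), and the rest of (ii) follows from (i).

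If $X_\varphi=X_{\varphi'}$, the two measures agree off $Z_\varphi\cup Z_{\varphi'}$, and this set is null for both by (4.5). Continuity follows from (ii). Monotonicity follows from Lemma 3.1 by approximation. $\square$

## 5. The variational problem

In this section we prove the inequality between consecutive quermassintegrals for the sets of Section 4. Put $\alpha=\frac{n-k}{n-k+1}$.

**Theorem 5.1.** *For $u$ as in Section 4 and every $\varphi\in\mathcal F$,*
$$W_k(X_\varphi)\ge W_{k-1}(X_\varphi)^\alpha.\tag{5.1}$$

We argue by induction on $k$, with $n-k$ fixed. For $k=1$, (5.1) follows from the isoperimetric inequality and Theorem 4.1. Let $k\ge2$, assume the theorem for $(n-1,k-1)$, and suppose that (5.1) fails for some set.

Let $\beta(X)\ge0$ be the average over $S^{n-1}$ of the support function of a nonempty compact set $X$. We can choose $b\in(0,1)$ and $\eta>0$ so that
$$J(X)=W_k(X)-bW_{k-1}(X)^\alpha+\eta\beta(X)$$
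has negative infimum over the nonempty sets $X_\varphi$.

Each such set $X$ has a largest defining function in $\mathcal F$, namely the supremum of the affine functions lying below $-u$ on $X$. Its domain is $\operatorname{conv}X$. Take these functions along a minimizing sequence, and pass to a subsequence along which they and their domains converge. The limit set is nonempty and lies in the limit of the domains. By Theorem 4.1 it minimizes $J$.

From now on $X$ is this minimizer, $\varphi$ is its largest defining function, and
$$v=u+\varphi,\qquad Z=Z_\varphi,\qquad K=\operatorname{conv}X.$$
Since $J(X)<0$,
$$W_k<bW_{k-1}^\alpha.\tag{5.2}$$

We shall use the following consequence of Carathéodory's theorem.

(E) *A continuous function on a compact set equals the supremum of its affine minorants at each extreme point of the convex hull of the set.*

In particular, $v=0$ on the set $\operatorname{ext}K$ of extreme points of $K$.

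Let $h$ be the support function of $K$. Let $\gamma$ be the image of normalized Lebesgue measure on $B_1$ under $p\mapsto(Dh(p),p)$. This is a probability measure carried by $\operatorname{ext}K\times B_1$.

**Lemma 5.1.** *The set $K$ has interior points.*

**Proof.** Suppose $K$ lies in a hyperplane $\Pi$. The restriction $u|_\Pi$ satisfies the assumptions of Section 4 for $(n-1,k-1)$. The set $\operatorname{Nor}X$ is the product of the corresponding set in $\Pi$ with a line. Hence $\Theta_j=\Theta^\Pi_{j-1}\otimes dp_n$, and (4.3) gives
$$W_j(X)=c_jW^\Pi_{j-1}(X),\qquad j=k-1,k.$$
Here $c_j$ depends only on $n$ and $j$, so it is the normalized quermassintegral $W_j$ of the unit disc in $\Pi$. The classical inequality (1.2) for this convex set gives $c_k\ge c_{k-1}^\alpha$. The induction hypothesis now yields (5.1) for $X$, contrary to (5.2). $\square$

**Lemma 5.2.** *We have $\gamma(Z)=0$.*

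**Proof.** Suppose that the cone $T=\{p:Dh(p)\text{ exists and lies in }Z\}$ has positive measure. Let $e\in T\cap S^{n-1}$ be a density point of $T$ at which $h$ is twice differentiable in the sense of Aleksandrov, with Hessian $M$. We claim that
$$\max\{\operatorname{dist}(x,Z):x\in K,\ x\cdot e\ge h(e)-t\}=o(\sqrt t).\tag{5.3}$$

Let $x_t$ lie in this cap, and put $\xi_t=(x_t-Dh(e))/\sqrt t$. The inequality $x_t\cdot(e+\sqrt t\zeta)\le h(e+\sqrt t\zeta)$ gives
$$\xi_t\cdot\zeta\le1+\tfrac12M\zeta\cdot\zeta+o(1)\quad\text{for every }\zeta.$$
So $\xi_t$ is bounded, and each limit point is orthogonal to $\ker M$. Suppose $\xi_t\to M\zeta$ along a sequence. By density, there are points $e_t=e+\sqrt t\zeta+o(\sqrt t)$ in $T$. Then $Dh(e_t)\in Z$ and $Dh(e_t)=x_t+o(\sqrt t)$. This proves (5.3).

By Egorov's theorem, along a sequence $t\to0$, (5.3) holds uniformly on a set $T'\subset S^{n-1}$ of positive measure. Let
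$$X_t=\{x\in X:x\cdot e\le h(e)-t\ \text{ for all }e\in T'\}.$$
This set belongs to our class, since it is obtained by setting $\varphi=\infty$ outside a closed convex set. It agrees with $X$ outside an $o(\sqrt t)$-neighbourhood of $Z$. By monotonicity, and by (4.5) with $j=k-1$,
$$W_k(X_t)\le W_k(X),\qquad W_{k-1}(X_t)\ge W_{k-1}(X)-o(t).$$
On the other hand $\beta(X_t)\le\beta(X)-t|T'|/|S^{n-1}|$. Since $W_{k-1}(X)>0$, we get $J(X_t)<J(X)$ for small $t$, a contradiction. $\square$

Next we derive the Euler–Lagrange inequality. Put
$$c=bW_{k-1}^{\alpha-1},\qquad\tau=\eta\gamma+(n-k)(\omega_{k+1}-c\,\omega_k).$$

**Lemma 5.3.** *Let $L$ be a smooth uniformly convex body, and let $g(p)=\min_{\xi\in L}\xi\cdot p$. Suppose $x_0\in\operatorname{ext}K\setminus Z$ and $g>0$ on $N(x_0)\setminus\{0\}$. Then there is $C$ such that, for all small $r$,*
$$\int_{E_r\times B_1}\hat g\,d\tau\le Cr\,(\omega_k+\omega_{k+1})(E_r),\qquad E_r=\operatorname{ext}K\cap B_r(x_0).\tag{5.4}$$

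**Proof.** We construct the variation on smooth approximations, pass to the limit, and then localize.

**Step 1.** Let $\varphi_i\to\varphi$ be smooth and regular, and put $\tilde\varphi_i(x)=\varphi_i(x)+Du(x_0)\cdot x$. There are $r_1,\delta>0$ such that $B_{2r_1}(x_0)$ misses $Z$ and, for large $i$,
$$|D\tilde\varphi_i|\ge\delta,\qquad g(D\tilde\varphi_i)\ge\delta|D\tilde\varphi_i|\quad\text{in }B_{2r_1}(x_0).\tag{5.5}$$
Indeed, let $x_i\to x_0$ and $q_i=D\tilde\varphi_i(x_i)$. A finite limit point of $q_i$ belongs to $\partial v(x_0)$. This set lies in $N(x_0)\setminus\{0\}$, because $v(x_0)=0$ and $x_0\notin Z$. If $|q_i|\to\infty$, the subgradient inequality and $\varphi_i\ge0$ show that every limit point of $q_i/|q_i|$ is an outer normal to $K$ at $x_0$. It therefore also lies in $N(x_0)$. This proves (5.5).

For $x\in B_{r_1}(x_0)$ and $0\le s\le s_0$, where $s_0\max_L|\xi|<r_1$, define
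$$\Psi_i(x,s)=\min_{\xi\in L}\tilde\varphi_i(x+s\xi).$$
This function is jointly convex in $(x,s)$, and it is increasing in $s$ by (5.5). Since $L$ is strictly convex and $D\tilde\varphi_i\ne0$, the equation
$$\xi=Dg\big(D\tilde\varphi_i(x+s\xi)\big)$$
has a unique solution in $L$, which attains the minimum. Its linearization $I-sD^2g\,D^2\tilde\varphi_i$ is invertible, because $D^2g\le0\le D^2\tilde\varphi_i$. Hence $\Psi_i$ is smooth, and
$$D_x\Psi_i=D\tilde\varphi_i(x+s\xi),\qquad\partial_s\Psi_i=g(D_x\Psi_i).$$

Let $r<r_1$. Let $\psi\ge0$ be a smooth convex function on $\mathbf R^n$ with $\operatorname{spt}\psi\cap K\subset B_r(x_0)$. Choose a compact convex neighbourhood $K'$ of $K$ with the same property. For small $t\ge0$ put
$$\varphi_i^t(x)=\Psi_i(x,t\psi(x))-Du(x_0)\cdot x\quad\text{on }K'\cap B_{r_1}(x_0).$$
Set $\varphi_i^t=\varphi_i$ on the rest of $K'$, and $\varphi_i^t=\infty$ outside $K'$. This function is locally convex on $K'$ and is at least $\varphi_i$, so it belongs to $\mathcal F$. For large $i$, the corresponding set $X_i^t$ lies in the interior of $K'$, and $X_i^0=X_{\varphi_i}$.

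As $i\to\infty$ and $t\to0$, we have $\varphi_i^t\to\varphi$ pointwise on $\operatorname{int}K$. Together with $\varphi_i^t\ge\varphi_i$ and Lemma 5.1, this gives $\varphi_i^t\to\varphi$ in $\mathcal F$.

**Step 2.** Write $q=D_x\Psi_i(x,t\psi(x))$. By (5.5), on $K'\cap B_r(x_0)$,
$$D(u+\varphi_i^t)=q+tg(q)D\psi+Du(x)-Du(x_0)=q+O(r+t)|q|.$$
The constants are independent of $i$, and the one multiplying $r$ is independent of $\psi$. For small $r$ and $t$, the function $\varphi_i^t$ is therefore regular, and $\partial X_i^t$ moves inward with speed
$$\frac{\psi g(q)}{|D(u+\varphi_i^t)|}=\psi\big(g(\nu)+O(r+t)\big).$$
By (3.1), Theorem 4.1 and the definition of $c$, the upper limit of $\frac d{dt}(W_k-bW_{k-1}^\alpha)(X_i^t)$, as $i\to\infty$ and $t\to0$, is at most
$$-(n-k)\int\psi\hat g\,d(\omega_{k+1}-c\,\omega_k)+Cr\int\psi\,d(\omega_k+\omega_{k+1}).\tag{5.6}$$

To estimate $\beta$, fix $t$ and let $x$ be a limit point of points of $X_i^t$. Then $x\in K$, and $x+t\psi(x)\xi\in\operatorname{dom}\varphi=K$ for some $\xi\in L$. So the upper limit of the support functions of $X_i^t$ is at most
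$$h_t(e)=\max_{x\in K}\min\{x\cdot e,\ h(e)-t\psi(x)g(e)\}\le h(e).$$
If $h$ is differentiable at $e$, the maximum points tend to $Dh(e)$ as $t\to0$. Hence
$$\liminf_{t\to0}\frac{h(e)-h_t(e)}t\ge\psi(Dh(e))\,g(e).$$
By Fatou's lemma,
$$\limsup_{t\to0}\ \limsup_{i\to\infty}\frac{\beta(X_i^t)-\beta(X)}t\le-\int\psi\hat g\,d\gamma.\tag{5.7}$$

Now $J(X_i^t)\ge J(X)$, and $W_j(X_i^0)\to W_j(X)$ for $j\le k$. From (5.6) and (5.7) we conclude that
$$\int\psi\hat g\,d\tau\le Cr\int\psi\,d(\omega_k+\omega_{k+1}).\tag{5.8}$$

**Step 3.** Let $E\subset E_r$ be compact, let $O$ be open with $E\subset O\subset B_r(x_0)$, and let $\varepsilon>0$ be small. Choose a continuous $f$ with $\mathbf 1_E\le f\le\mathbf 1_O$. By (E) and compactness, there are affine functions $a_1,\dots,a_l$, lying below $f$ on $K$, whose maximum exceeds $1-\varepsilon$ on $E$.

Let $\psi$ be a sufficiently fine mollification of $\max(0,a_1-\varepsilon,\dots,a_l-\varepsilon)$. Then $\psi$ is convex, and
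$$0\le\psi\le1\ \text{ on }K,\qquad\psi\ge1-3\varepsilon\ \text{ on }E,\qquad\operatorname{spt}\psi\cap K\subset O.$$
The measures $\gamma,\omega_k,\omega_{k+1}$ are finite over $B_r(x_0)$. So such functions $\psi$ approximate $\mathbf 1_{E_r}$ in $L^1$ of these measures, and (5.4) follows from (5.8). $\square$

**Proof of Theorem 5.1.** Work in one of the balls given by Lemma 4.1, and apply Section 2 to $w=\Lambda v^+$.

If $x=Dh(p)$, then $w(z)\ge p\cdot(z-x)$ for all $z$, because $w\ge0$ on $K$ and $w=\infty$ outside $K$. By (2.2) and (2.3),
$$|B_1|\,\gamma\le\Theta_n\llcorner\{A\ge0\}.\tag{5.9}$$
We may therefore disintegrate $\gamma$ and $\omega_j$ with respect to $m$. Denote the fibre measures by $\gamma_x$ and $\omega_{j,x}$. The mass of $\omega_{j,x}$ is $\theta_j/|B_1|$, and that of $\gamma_x$ is at most $\theta^+/|B_1|$.

Fix a countable dense family of smooth uniformly convex bodies $L$. Divide (5.4) by $m(B_r(x_0))$ and use the Besicovitch differentiation theorem. For $m$-a.e. $x\in\operatorname{ext}K$ in our ball, we obtain
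$$\eta\int\hat g\,d\gamma_x+(n-k)\int\hat g\,d(\omega_{k+1,x}-c\,\omega_{k,x})\le0\tag{5.10}$$
for each $g$ in the family that is positive on $N(x)\setminus\{0\}$. The cone $N(x)$ is closed, by Lemma 4.1. So, by uniform approximation, (5.10) holds for every minimum of finitely many linear functions that are positive on $N(x)\setminus\{0\}$.

There is at least one such linear function $\xi_0\cdot p$. Indeed, let $a$ be a semiconvexity constant of $v$. Since $v(x)=0$ and $0\notin\partial v(x)$, the convex function $v+\frac a2|\cdot-x|^2$ is negative somewhere. By Lemma 5.1 it is negative on a ball. Thus $X$ contains the convex hull of $x$ and this ball, and we may take $\xi_0$ to be $x$ minus its centre.

We claim that for $m$-a.e. such $x$,
$$\gamma_x(B_1)\le c^{n-k}\omega_{k,x}(B_1).\tag{5.11}$$
If $\theta_k(x)=0$, then (5.10) with $g(p)=\xi_0\cdot p$ gives $\gamma_x=0$.

Suppose $\theta_k(x)>0$. Then $d\le k$, and $A\in\overline\Gamma_{k+1-d}$ on $P=\operatorname{ri}N(x)\cap B_1$. We have $\sigma_{k-d}(A)>0$ throughout $P$. For $d<k$ this holds because its $(k-d)$-th root is concave, nonnegative and not identically zero. By Lemma 2.2, the density
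$$F=\frac{d\omega_{k+1,x}}{d\omega_{k,x}}=\frac{\binom nk\,\sigma_{k+1-d}(A)}{\binom n{k+1}\,\sigma_{k-d}(A)}$$
is a nonnegative concave function on $P$.

By (4.3), applied for rational $t$, the measure $\omega_{k,x}$ is a product in polar coordinates with radial factor $kt^{k-1}dt$, and $F$ is homogeneous of degree one. Put $\overline F(p)=\frac k{k+1}F(p)/|p|$. Then for every bounded Borel $g$,
$$\int\hat g\,d\omega_{k+1,x}=\int\hat g\,\overline F\,d\omega_{k,x}.\tag{5.12}$$

Let $\xi_1,\xi_2,\dots$ be supergradients of $F$ at a dense sequence of points of $P$. By homogeneity, $\xi_i\cdot p\ge F(p)\ge0$ on $P$, with equality at the $i$-th point. Hence the functions
$$g_l(p)=\min_{1\le i\le l}(\xi_i+\xi_0/l)\cdot p$$
are admissible in (5.10) and decrease to $F$ on $P$. Dropping the nonnegative $\gamma_x$ term and letting $l\to\infty$, we obtain
$$\int\overline F(\overline F-c)\,d\omega_{k,x}\le0.$$
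Since $c(\overline F-c)\le\overline F(\overline F-c)$, it follows from (5.12) that $\theta_{k+1}\le c\,\theta_k$. Theorem 2.1 now gives $\theta^+\le c^{n-k}\theta_k$, and (5.11) is proved.

Countably many of our balls cover $X\setminus Z$. Integrate (5.11), and use Lemma 5.2 and (5.2). Since $(\alpha-1)(n-k)=-\alpha$, we arrive at
$$1=\gamma(\operatorname{ext}K\setminus Z)\le c^{n-k}W_k=b^{n-k}\frac{W_k}{W_{k-1}^\alpha}<b^{n-k+1}<1.$$
This contradiction proves the theorem. $\square$

## 6. The quermassintegral inequalities

It remains to approximate a given domain by the sets of Section 4.

**Lemma 6.1.** *Let $\Omega$ be bounded and $k$-convex, with $C^2$ boundary. Then $\Omega$ is a $C^2$ limit of smooth domains $\{u<0\}$, where $u$ is as in Section 4 and has $0$ as a regular value.*

**Proof.** Let $\delta=\operatorname{dist}(\cdot,\partial\Omega)$. In $\Omega$, near the boundary, the eigenvalues of $\delta^2D^2(1/\delta)$ are
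$$\lambda_i=\frac{\kappa_i}{1-\delta\kappa_i}\quad(1\le i\le n-1)\qquad\text{and}\qquad\frac2\delta,$$
where the $\kappa_i$ are the principal curvatures at the nearest boundary point. For small $\delta$ we have $\kappa_i\le\lambda_i-\frac\delta2\lambda_i^2$. In particular $\lambda\in\overline\Gamma_k$. Since $\sigma_k(\lambda+t\kappa)$ is nondecreasing for $t\ge0$,
$$0\le\sum_i\frac{\partial\sigma_k}{\partial\lambda_i}\kappa_i\le k\sigma_k-\frac\delta2\big(\sigma_1\sigma_k-(k+1)\sigma_{k+1}\big),$$
where all symmetric functions are evaluated at $\lambda$. It follows that $\sigma_{k+1}+\frac2\delta\sigma_k\ge0$. Thus $D^2(1/\delta)\in\overline\Gamma_{k+1}$ on some strip $\{0<\delta<\delta_0\}$.

Let $\chi$ be smooth, convex and nondecreasing, vanishing exactly on $(-\infty,2/\delta_0]$. For small $\varepsilon,\varepsilon'>0$, the function
$$\chi(1/\delta)-\chi(1/\varepsilon)+\varepsilon'|x|^2$$
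is $C^2$ in $\Omega$ and has Hessian in $\Gamma_{k+1}$. Approximate it in $C^2$ on $\{\delta\ge\varepsilon/2\}$ by a smooth function. Extend the approximation so that it is positive outside this set and constant near infinity. For small $\varepsilon'$ and a close approximation, its negative set is $C^2$ close to $\{\delta>\varepsilon\}$. Finally let $\varepsilon\to0$. $\square$

**Theorem 6.1.** *Let $1\le k\le n-2$, and let $\Omega\subset\mathbf R^n$ be a nonempty bounded $k$-convex open set with $C^2$ boundary. Then*
$$W_l(\Omega)^{1/(n-l)}\le W_j(\Omega)^{1/(n-j)}\qquad\text{for all }0\le l<j\le k.$$
*Equality holds for some pair $l<j$ if and only if $\Omega$ is a ball.*

**Proof.** A $k$-convex domain is $j$-convex for every $j\le k$. So it suffices, both for the inequality and for the equality case, to consider the pair $(k-1,k)$. The inequality follows from Lemma 6.1 and Theorem 5.1 with $\varphi=0$.

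Balls clearly give equality. Conversely, suppose equality holds, and scale so that $W_{k-1}=W_k=1$. Write $p_j=H_j/\binom{n-1}j$. Let $\Sigma_+$ be the open subset of $\partial\Omega$ where all principal curvatures are positive.

Small deformations of either sign supported in $\Sigma_+$ preserve $k$-convexity. Hence $W_k-W_{k-1}^\alpha$ is stationary under them. Formula (3.1), which extends to $C^2$ boundaries by approximation, gives $p_k=p_{k-1}$ on $\Sigma_+$. By Newton's inequalities,
$$p_{n-1}\le p_{k-1}(p_k/p_{k-1})^{n-k}=p_{k-1}\quad\text{on }\Sigma_+.$$
Since $n-k\ge2$, equality at a point forces all principal curvatures there to equal $1$. The Gauss image of $\Sigma_+$ covers almost all of the sphere, so
$$|S^{n-1}|\le\int_{\Sigma_+}p_{n-1}\le\int_{\Sigma_+}p_{k-1}\le|S^{n-1}|.$$
Thus all principal curvatures equal $1$ on $\Sigma_+$. This set is therefore closed as well as open, and it consists of exactly one unit sphere.

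Finally, the second fundamental form of any component of $\partial\Omega$ is definite at a point farthest from the origin. It is positive definite there, because $H_1\ge0$. So every component meets $\Sigma_+$, and $\partial\Omega=\Sigma_+$. $\square$

## 7. Remarks

Theorem 6.1 applies to domains of complicated shape. For instance, a sufficiently thin tubular neighbourhood of any closed submanifold of dimension at most $n-k-1$ is $k$-convex, however the submanifold is knotted or packed. Theorem 5.1 also covers arbitrary intersections of the sets $\{u+a\le0\}\cap\{u\le0\}$, with $a$ affine. These may have edges, cusps and pinched necks.

The remaining inequality in Trudinger's problem amounts to (5.1) for domains that are only $(k-1)$-convex. In our proof the sign of $H_k$ is used in Lemma 3.1, Lemma 4.2 and Theorem 2.1. It also ensures that $F\ge0$, so that $F$ is an admissible inward speed.

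This last use appears to be the main obstacle. As a model, take the fibre to be $[0,1]$ with Lebesgue measure, and let $F(s)=M(3s-2)$. Then $\int_0^1gF\,ds\le0$ for every nonnegative concave $g$, however large $M>0$ is. So once $F$ changes sign, inequalities of the form $\int g(F-c)\le0$ no longer control its positive part.
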